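\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\W}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\V}{\mathbb V}
\newcommand{\bo}{{\boldsymbol\omega}}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
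\newcommand{\ind}{\mathbf 1}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The Euclidean $\phi^4_2$ theory as a limit of a Bose gas\\ in infinite volume, up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the reduced density matrices of a weakly interacting two-dimensional Bose gas converge to the correlation functions of the complex Euclidean $\phi^4_2$ theory on the whole plane. No relation between the thermodynamic limit and the field theory limit is required, and the result holds for every mass parameter at which the field theory has finite susceptibility. In this phase the density matrices decay exponentially, uniformly in the domain and in a nonnegative external potential. Outside of it, no such uniform bound holds. As a consequence, the critical density of the gas at coupling $g$ satisfies $2\pi\beta\rho_c\geq\log(\Xi/g)-o(1)$, where $\Xi$ is determined by the critical point of the field theory. This is one half of the formula of Prokof'ev, Ruebenacker and Svistunov. The proof combines a finite-size criterion for interacting Brownian loops with a classical limit that is uniform over all time-dependent repulsive potentials.
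\end{abstract}

\section{Introduction}

The complex Euclidean $\phi^4_2$ theory is the probability measure on fields $\phi\colon\R^2\to\mathbb C$ that is formally proportional to $\ee^{-\mathcal S(\phi)}\,\mathrm D\phi$, where
\begin{equation}\label{action}
\mathcal S(\phi)=\int\dd x\,\bar\phi(x)\Bigl(-\frac\Delta2+\kappa+U(x)\Bigr)\phi(x)+\frac12\int\dd x\,\wick{|\phi(x)|^4}\,.
\end{equation}
Here $\kappa\in\R$ is a mass parameter, $U\geq0$ is an external potential, and the colons denote Wick ordering. The construction of such measures on the plane goes back to Nelson and to Guerra, Rosen and Simon \cite{Nelson,GRS,Simon}. For $U=0$ and large $\kappa$, correlations decay exponentially. At a critical value $\kappa_c$ the theory is expected to undergo a Berezinskii--Kosterlitz--Thouless transition.

A principal use of this measure in physics is to locate the phase transition of a quantum gas. Consider bosons in the plane at inverse temperature $\beta$, with Hamiltonian
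\begin{equation}\label{physH}
-\sum_i\frac{\Delta_i}2+g\sum_{i<j}v(x_i-x_j)\,,\qquad v\geq0\,,\quad\int v=1\,.
\end{equation}
However small $g$ is, the transition is out of the reach of perturbation theory, but the long-wavelength modes that drive it are expected to be described by \eqref{action}. On this basis Prokof'ev, Ruebenacker and Svistunov \cite{PRS} predicted that the critical density satisfies
\begin{equation}\label{PRS}
2\pi\beta\rho_c=\log\frac\Xi g+o(1)\qquad(g\to0)\,,
\end{equation}
with a constant $\Xi$ fixed by the critical point of the field theory. Their simulations give $\Xi=380\pm3$. The leading logarithm had been found earlier \cite{Popov,FH}, and the same reasoning underlies the prediction \cite{BBHLV} for the critical temperature in three dimensions.

The best rigorous bound we know of is that of Seiringer and Ueltschi \cite{SU}. In the present notation, they prove exponential decay of correlations for $2\pi\beta\rho\leq\log g^{-1}-O(\log\log g^{-1})$. Their argument, like its recent three-dimensional refinement \cite{NNSS}, works at negative chemical potential, where the gas is dominated by the ideal gas. The critical region lies at positive chemical potential.

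The passage from the gas to a classical field was made rigorous in one dimension and for nonlocal interactions in \cite{LNR15,FKSS17,LNR21,FKSS22}. The local theory on the two-dimensional torus was derived by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS25}. Shorter interaction ranges, three dimensions and higher-order interactions are treated in \cite{NZZ,JR,Liang,NYZ}. Caraci, Knowles, Ranallo and Torres Giesteira \cite{CKRT}, whose work is the starting point of this paper, derived the local theory in a trap. In all of these works the gas is confined to a fixed torus or trap, so that there is no phase transition. A version in infinite volume is known on the lattice, for interactions weak enough that a cluster expansion converges \cite{FKSS23}.

In this paper we remove the confinement. We derive the $\phi^4_2$ theory on $\R^2$ from the Bose gas \emph{throughout the massive phase} of the field theory, and deduce the inequality $\geq$ in \eqref{PRS}. We do not prove the opposite inequality, which would require the construction of the superfluid phase arbitrarily close to the critical point.

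The difficulty is that the differences between the gas and the field, although small per unit volume, are extensive, and that no convergent expansion is available near $\kappa_c$. The field theory is controlled there by correlation inequalities, which are not known for the gas. We show that the one inequality that matters, monotonicity in the external potential, can be recovered locally in the limit, and that this suffices to run a finite-size criterion for the gas itself. To this end we have to understand the classical limit in an \emph{arbitrary} inhomogeneous environment, which may be rough, large, and dependent on imaginary time. Section \ref{sec:strategy} explains this in more detail.

\section{Setup and main results}

\subsection{Classical field theory}
Let $G=(1-\Delta/2)^{-1}$ on $\R^2$, with kernel $G(x-y)$. A \emph{potential} is a locally bounded Borel function $U\colon\R^2\to[0,\infty)$. Let $B$ be an open square, with sides parallel to the axes, and let $\phi$ be the complex Gaussian field with covariance $G^{B,U}=(1-\Delta_B/2+U)^{-1}$, where $\Delta_B$ is the Dirichlet Laplacian. We set
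\begin{equation}\label{defV}
V=\int_B\dd x\,\Bigl(\frac12\wick{|\phi(x)|^4}+(\kappa-1)\wick{|\phi(x)|^2}\Bigr),\qquad
\gamma_p^{B,U}(\bx,\by)=\frac{\E\bigl[\prod_{i=1}^p\phi(x_i)\bar\phi(y_i)\,\ee^{-V}\bigr]}{\E[\ee^{-V}]}\,.
\end{equation}
Wick ordering refers to $G$, whatever $B$ and $U$; this is the half-Dirichlet convention. We extend $\gamma_p^{B,U}$ by zero, and write $\gamma[f]=\int f\gamma$ for any kernel $\gamma$. We use the following classical facts.

\begin{prop}\label{prop:known}
\leavevmode
\begin{enumerate}
\item $\ee^{-V}\in L^r$ for all $r<\infty$.
\item $\gamma_p^{B,U}$ is a nonnegative function, nondecreasing in $B$ and nonincreasing in $U$ and $\kappa$.
\item If $U\leq U'$ then, with $\gamma=\gamma_1^{B,0}$,
\[
(\gamma_p^{B,U}-\gamma_p^{B,U'})(\bx,\by)\leq\int_B\dd z\,(U'-U)(z)\sum_{\pi\in S_p}\sum_{i=1}^p\gamma(x_i,z)\gamma(z,y_{\pi(i)})\prod_{j\neq i}\gamma(x_j,y_{\pi(j)})\,.
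\]
\end{enumerate}
\end{prop}

For (i) and for the convergence of the lattice approximation, see \cite{GRS} and \cite[Chapters VII, VIII]{Simon}; these arguments do not depend on the number of components, cf.\ \cite{DN}. On the lattice, (ii) is Ginibre's inequality \cite{Ginibre70}. Part (iii) is the Gaussian inequality for two components \cite{Bricmont,BFS}, applied to the derivative in $U(z)$. Indeed, in the random walk expansion of $\langle|\phi(z)|^2\prod_i\phi(x_i)\bar\phi(y_i)\rangle$, each walk sums, given the others, to a two-point function with an increased potential.

By (ii), the correlation functions on the plane, $\gamma_p^U=\sup_B\gamma_p^{B,U}$, exist with values in $[0,\infty]$, and $\gamma_1^0(x,y)=S(x-y)$ for some function $S$. For $a\geq0$ we define the weighted susceptibility
\[
\chi_a(\kappa)=\int\dd x\,S(x)\,\ee^{a|x|}\,.
\]
The \emph{massive phase} is the set $\{\kappa:\chi_0(\kappa)<\infty\}$. It contains all large $\kappa$, it is an interval by (ii), and its infimum is by definition $\kappa_c$.

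\subsection{Quantum many-body system}
We describe the gas by a semiclassical parameter $\nu\to0$ and an interaction range $\eps$.

\begin{assumption}\label{ass}
The function $v\geq0$ is even, continuous and supported in the unit disc, with $\int v=1$ and $v(0)>0$. We write $v^\eps=\eps^{-2}v(\cdot/\eps)$, and $\eps=\eps(\nu)$ satisfies
\[
\exp(-\nu^{-1/2})\leq\eps\leq\sqrt\nu\,.
\]
\end{assumption}

For a bounded open set $\Lambda$ and a potential $U$, consider on $L^2_{\mathrm{sym}}(\Lambda^n)$ the Hamiltonian
\[
\mathbb H_n=\sum_{i=1}^n\Bigl(-\frac{\Delta_i}2+U(x_i)\Bigr)+\nu\sum_{i<j}v^\eps(x_i-x_j)
\]
with Dirichlet boundary conditions. The grand canonical state is proportional to $\bigoplus_n\ee^{-\nu(\mathbb H_n-\mu n)}$, and its reduced density matrices are
\[
\Gamma_p^{\Lambda,U}(\bx,\by)=\bigl\langle a^*(y_1)\cdots a^*(y_p)\,a(x_1)\cdots a(x_p)\bigr\rangle\,.
\]
The chemical potential does not depend on $\Lambda$ or $U$. With $\psi^t(x)=(2\pi t)^{-1}\ee^{-|x|^2/2t}$, it is
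\begin{equation}\label{mu}
\mu=\varrho_\nu+\tau_\nu-\kappa\,,\qquad\varrho_\nu=G_\nu(0)\,,\quad\tau_\nu=\int v^\eps G_\nu\,,\quad G_\nu=\nu\sum_{t\in\nu\N^*}\ee^{-t}\psi^t\,.
\end{equation}
Note that $2\pi\varrho_\nu=\log\nu^{-1}+O(\nu)$. Moreover $0\leq\varrho_\nu-\tau_\nu\leq C$, since $\psi^t(0)-\int v^\eps\psi^t\leq C\eps^2/t^2$.

\subsection{Results}
Assumption \ref{ass} is in force throughout. Our first result shows that the gas is uniformly massive precisely when the field theory is massive.

\begin{theorem}\label{thm:decay}
Let $\kappa\in\R$ and $a\geq0$.
\begin{enumerate}
\item If $\chi_a(\kappa)<\infty$, there are $a'>a$ and $C,\nu_0>0$ such that, for all $\nu\leq\nu_0$, all $\Lambda$ and $U$, and all $p$,
\[
\nu^p\,\Gamma_p^{\Lambda,U}(\bx,\by)\leq\sum_{\pi\in S_p}\prod_{i=1}^pC\Bigl(1+\log_+\frac1{|x_i-y_{\pi(i)}|}\Bigr)\ee^{-a'|x_i-y_{\pi(i)}|}\,.
\]
\item If $\chi_a(\kappa)=\infty$, then $\sup_{B,x}\int\dd y\,\nu\Gamma_1^{B,0}(x,y)\,\ee^{a|x-y|}\to\infty$ as $\nu\to0$.
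\end{enumerate}
\end{theorem}

Our second result identifies the limit. We write $\Lambda\to\R^2$ if $\Lambda$ eventually contains every compact set.

\begin{theorem}\label{thm:conv}
Let $\kappa$ be in the massive phase and let $U$ be a potential. If $\nu\to0$ and $\Lambda\to\R^2$, with no relation between the two limits, then
\[
\nu^p\,\Gamma_p^{\Lambda,U}\to\gamma_p^U\qquad\text{in }L^r_{\mathrm{loc}}(\R^{4p})
\]
for all $p$ and all $r<\infty$. Moreover, $\gamma_1^U-G$ is continuous, and $\nu\Gamma_1^{\Lambda,U}-G_\nu\to\gamma_1^U-G$ locally uniformly.
\end{theorem}

In particular, the renormalised density $n(\kappa)=(S-G)(0)=\langle\wick{|\phi(0)|^2}\rangle$ is well defined and nonincreasing in the massive phase. The constant in \eqref{PRS} is
\begin{equation}\label{Xi}
\Xi=\lim_{\kappa\downarrow\kappa_c}\ee^{2\pi n(\kappa)}\in(0,\infty]\,.
\end{equation}

\begin{cor}\label{cor:Tc}
Fix $\beta>0$, a range $r\in(0,\sqrt\beta\,]$, and $0<\Xi'<\Xi$. There are $g_0,c,C>0$ such that the following holds for $g\leq g_0$. Consider grand canonical states of \eqref{physH}, with $v$ replaced by $v^r$, in Dirichlet squares of side $L\to\infty$, whose mean densities converge to some $\rho$ satisfying
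\[
2\pi\beta\rho\leq\log(\Xi'/g)\,.
\]
Then for all large $L$ the one-particle density matrix is bounded by $C\ee^{-c\sqrt g\,|x-y|}$ for $|x-y|\geq g^{-1/2}$.
\end{cor}

Thus, if $\rho_c$ denotes the density at which exponential decay first fails,
\[
\liminf_{g\to0}\,\bigl(2\pi\beta\rho_c-\log g^{-1}\bigr)\geq\log\Xi\,.
\]

\begin{remark}
One expects that $\kappa_c>-\infty$ and $\Xi<\infty$. We neither prove nor use this. Outside the massive phase, the only statement we make in infinite volume is Theorem \ref{thm:decay} (ii).
\end{remark}

\begin{remark}
In Assumption \ref{ass} the range of the interaction is at most the thermal wavelength $\sqrt\nu$, and it may be far smaller than the distance between particles. The derivations cited in the introduction require $\eps\gg\sqrt\nu$; the widest range among them, $\eps=\nu^\eta$ with $\eta<1/2$, is that of \cite{Liang}. The lower bound on $\eps$ keeps the Born approximation accurate. Hard cores, which are allowed in \cite{SU}, are not covered.
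\end{remark}

\section{Strategy of the proof}\label{sec:strategy}

We fix $\kappa$ and always take $\nu$ small enough. Constants $C,c>0$ depend only on $v$ and $\kappa$, unless stated otherwise. Sums over $s$ and $t$ run over $\nu\N^*$.

\subsection{Loops and obstacles}
A path is a continuous map $\omega\colon[0,|\omega|]\to\R^2$. Let $\W^t_{x,y}$ be the Wiener measure on paths of duration $t$ from $x$ to $y$, of total mass $\psi^t(x-y)$. The free measures on open paths and on loops are
\[
\W_\nu=\nu\sum_t\int\dd x\,\dd y\,\W^t_{x,y}\,,\qquad\LL_\nu=\nu\sum_t\frac1t\int\dd x\,\W^t_{x,x}\,.
\]
We define $\W_0$ and $\LL_0$ in the same way, with $\int\dd t$ in place of $\nu\sum_t$. The loop measures are invariant under rotation of the time parameter.

Let $\bo$ be a finite family of paths with durations in $\nu\N^*$, and let $|\bo|$ be its total duration. It splits into \emph{legs} $\ell\colon[0,\nu]\to\R^2$, and we set
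\[
\V(\bo)=\nu\sum_{\{\ell,\ell'\}}\int_0^\nu\dd r\,v^\eps(\ell_r-\ell'_r)\,,\qquad I_\nu(\bo)=\V(\bo)-\tau_\nu|\bo|\,,\qquad\xi_\bo(r,x)=\nu\sum_\ell v^\eps(x-\ell_r)\,.
\]
The first sum is over pairs of distinct legs, and $\xi_\bo$ is extended $\nu$-periodically in $r$. For any function $\xi(r,x)$ we write $\xi(\bo)=\sum_{\omega\in\bo}\int_0^{|\omega|}\dd r\,\xi(r,\omega_r)$. Then
\[
\V(\bo\cup\bo')=\V(\bo)+\V(\bo')+\xi_\bo(\bo')\,,\qquad\xi_\bo(\bo')=\xi_{\bo'}(\bo)\geq0\,.
\]

An \emph{obstacle} is a weight of the form $M(\bo)=\ind_{\bo\subset\Lambda}\,\ee^{-\xi(\bo)}$, where $\Lambda$ is bounded and open, and $\xi\geq0$ is bounded, measurable and $\nu$-periodic in time. We write $\bar\xi$ for the time average of $\xi$. If $M$ is an obstacle, so are its translates, its time reversal, its time shifts $\theta_rM$, and
\[
M^\bo=M\ee^{-\xi_\bo}\,.
\]
For $\sigma\in[0,\infty]$, the gas of loops of duration at most $\sigma$ has the partition function
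\[
Z_\sigma(M)=\sum_{n\geq0}\frac1{n!}\int\LL_\nu^{\otimes n}(\dd\eta)\,\ind_{\max_i|\eta_i|\leq\sigma}\,M(\eta)\,\ee^{\mu|\eta|-\V(\eta)}\,.
\]
This is finite: since $v(0)>0$, the energy of $N$ legs in $\Lambda$ grows quadratically in $N$. Let $\PP^M_\sigma$ be the corresponding law of $\eta$, and define
\[
R^M_\sigma(\bo)=\ee^{\mu|\bo|-\V(\bo)}\,\frac{Z_\sigma(M^\bo)}{Z_\sigma(M)}\,,\qquad w^M_\sigma=MR^M_\sigma\,,\qquad K^M_{\sigma,t}(x,y)=\int\W^t_{x,y}(\dd\omega)\,w^M_\sigma(\omega)\,.
\]
For $T\in[1,\infty]$ and a function $f$ on $\R^{4p}$, let
\[
Q^T_\nu(M;f)=\int\W_\nu^{\otimes p}(\dd\bo)\,f(\partial\bo)\,\ind_{\max_i|\omega_i|\leq T}\,w^M_T(\bo)\,,
\]
where $f(\partial\bo)=\sum_{\pi\in S_p}f(\bx,\pi\by)$ and $\bx,\by$ are the initial and final points of $\bo$. Ginibre's form of the Feynman--Kac formula \cite{Ginibre71} states that
\begin{equation}\label{FK}
\nu^p\,\Gamma_p^{\Lambda,U}[f]=Q^\infty_\nu(\ind_\Lambda\ee^{-U};f)\,,\qquad\nu\Gamma_1^{\Lambda,U}(x,y)=\nu\sum_tK^{\ind_\Lambda\ee^{-U}}_{\infty,t}(x,y)\,.
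\end{equation}

The next three identities follow directly from the definitions. First, $w^M_\sigma(\bo)$ depends only on the legs of $\bo$, and
\begin{equation}\label{chain}
w^M_\sigma(\bo\cup\bo')=w^M_\sigma(\bo)\,w^{M^\bo}_\sigma(\bo')\,.
\end{equation}
Second, let $\sigma'\leq\sigma$, let $B$ be a square or $\R^2$, and let $\eta'$ consist of the loops of $\eta$ that are longer than $\sigma'$ or not contained in $B$. Given $\eta'$, the other loops have law $\PP^{\ind_BM^{\eta'}}_{\sigma'}$. Hence
\begin{equation}\label{DLR}
w^M_\sigma(\bo)=\E^M_\sigma\bigl[w_{\sigma'}^{\ind_BM^{\eta'}}(\bo)\bigr]\qquad\text{for }\bo\subset B\,.
\end{equation}
Third, for $F\geq0$,
\begin{equation}\label{Mecke}
\E^M_\sigma\sum_{\omega\in\eta}F(\omega,\eta\setminus\omega)=\int_{|\omega|\leq\sigma}\LL_\nu(\dd\omega)\,w^M_\sigma(\omega)\,\E_\sigma^{M^\omega}F(\omega,\eta)\,.
\end{equation}
Rotating all loops by $r$ preserves $\V$. Therefore \eqref{Mecke} gives
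\begin{equation}\label{density}
\E^M_\sigma\,\xi_\eta(r,\cdot)=v^\eps*\rho^M_\sigma(r,\cdot)\,,\qquad\rho^M_\sigma(r,x)=\nu\sum_{t\leq\sigma}K^{\theta_rM}_{\sigma,t}(x,x)\,.
\end{equation}
The corresponding density of the ideal gas at zero chemical potential is $\varrho^\sigma-u^M_\sigma$, where
\[
\varrho^\sigma=\nu\sum_{s\leq\sigma}\psi^s(0)\,,\qquad u^M_\sigma=\nu\sum_{s\leq\sigma}\psi^s(0)\,k^M_s\,,\qquad k_s^M(r,x)=\frac1{\psi^s(0)}\int\W^s_{x,x}\,(1-\theta_rM)\,.
\]

\subsection{The two main steps}
By \eqref{chain}, a long open path can be cut into pieces, each of which sees the others as an obstacle. By \eqref{DLR}, each piece sees everything outside a fixed square as an obstacle too. Hence exponential decay in all volumes follows from a single estimate, in one square and for bounded durations, provided that this estimate is uniform over all obstacles. Such finite-size criteria go back to Hammersley, Simon and Lieb \cite{Hammersley,Simon80,Lieb}. Treating part of a path as a potential for the rest is the mechanism of Brydges, Fr\"ohlich and Spencer \cite{BFS}.

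The first step is ultraviolet stability, uniformly in the obstacle.

\begin{prop}\label{prop:UV}
There are $t_0\in(0,1)$ and $C$ such that the following holds for all obstacles $M$.
\begin{enumerate}
\item For $\sigma\in[1,\infty]$, $t\in\nu\N^*$ and $j=1,2$, we have $\int\W^t_{x,y}\,M(R^M_\sigma)^j\leq C\ee^{Ct}\psi^{2t}(x-y)$.
\item For $t\leq t_0$ and $\sigma\geq t$, we have $K^M_{\sigma,t}(x,y)\leq\int\W^t_{x,y}\,M+Ct^{1/4}\psi^{2t}(x-y)$.
\item For $\sigma\leq t_0$, we have $|\rho^M_\sigma-\varrho^\sigma+u^M_\sigma|\leq C\sigma^{1/4}$.
\end{enumerate}
\end{prop}

The issue here is that an obstacle depletes the short loops, whose repulsion was meant to cancel the divergent chemical potential. It thereby creates an \emph{attractive} potential $-u^M_\sigma$, of depth up to order $\log\nu^{-1}$. The same mismatch is behind the counterterm functions of \cite{CKRT}. We control it by a Hardy-type inequality, which shows that an obstacle always kills more than it attracts.

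We often use (i) in the form
\begin{equation}\label{CS}
\int\W^t_{x,y}\,w^M_\sigma F\leq C\ee^{Ct}\,\psi^{2t}(x-y)^{1/2}\Bigl(\int\W^t_{x,y}\,MF^2\Bigr)^{1/2}.
\end{equation}
By \eqref{chain}, any bound for one path that is uniform in $M$ gives a product bound for several paths.

The second step shows that, in the limit, an arbitrary obstacle acts as a static potential. Proposition \ref{prop:known} (ii) then tells us that it can only decrease correlations.

\begin{prop}\label{prop:local}
Let $B$ be a square. There are numbers $Q_0^T(U;f)$, indexed by $T\in[1,\infty)$, potentials $U$, and continuous functions $f$ on $\R^{4p}$, with the following properties.
\begin{enumerate}
\item $\lim_{\nu\to0}Q^T_\nu(\ind_B\ee^{-U};f)=Q^T_0(U;f)$ and $\lim_{T\to\infty}Q^T_0(U;f)=\gamma_p^{B,U}[f]$.
\item Let $\nu_n\to0$ and let $M_n$ be obstacles of period $\nu_n$. After passing to a subsequence, there are potentials $U_m$ such that, for all $T$ and $f$,
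\[
\lim_{n\to\infty}Q^T_{\nu_n}(\ind_BM_n;f)=\lim_{m\to\infty}Q^T_0(U_m;f)\,.
\]
If $M_n=\ind_B\ee^{-U-\xi_n}$, then moreover, for every $c>0$,
\begin{equation}\label{Umclose}
\limsup_m\int_B\dd z\,\ee^{-c|z|}|U_m-U|\leq\limsup_n\int_B\dd z\,\ee^{-c|z|}\,\bar\xi_n\,.
\end{equation}
\end{enumerate}
\end{prop}

\subsubsection*{Outline of the paper}
Proposition \ref{prop:UV} is proved in Section \ref{sec:UV}. Section \ref{sec:static} contains the reduction to static potentials, and Section \ref{sec:local} the proof of Proposition \ref{prop:local}. The main results are deduced in Section \ref{sec:main}. Appendix \ref{app} collects estimates on the self-interaction of free Brownian motion.

\section{Proof of Proposition \ref{prop:UV}}\label{sec:UV}

We denote by $X$ a planar Brownian motion with an arbitrary starting point, and we define
\begin{align*}
D^M_\sigma(\bo)&=(v^\eps*u^M_\sigma)(\bo)=\int_{|\omega'|\leq\sigma}\LL_\nu(\dd\omega')\,(1-M(\omega'))\,\xi_\bo(\omega')\,,\\
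J_\sigma(\bo)&=\int_{|\omega'|\leq\sigma}\LL_\nu(\dd\omega')\,\xi_\bo(\omega')^2\,.
\end{align*}
Under unions of families, $D^M_\sigma$ is additive, $J_\sigma^{1/2}$ is subadditive, and $I_\nu$ is superadditive.

We pass from bridges to $X$ by \emph{halving}. A path of duration $t\geq2\nu$ is cut at time $\nu\lfloor t/2\nu\rfloor$ into halves $\omega^1,\omega^2$. Under $\W^t_{x,y}$, the laws of $\omega^1$ and of the reversal of $\omega^2$ are bounded by $C/t$ times the law of $X$. The functionals $I_\nu$ and $J_\sigma$ are invariant under reversal, and so is $D^M_\sigma$ if $M$ is reversed as well.

\begin{lemma}[Hardy-type inequality]\label{lem:Hardy}
For every obstacle $M$, every duration of $X$, and all $n\geq1$,
\[
\E\bigl[M(X)\,D^M_\sigma(X)^n\bigr]\leq n!\,(C\sigma)^n\,.
\]
\end{lemma}

\begin{proof}
Let $M_{[r,r']}$ be the weight that $M$ gives to $X$ during the time interval $[r,r']$, and let $\E_{r,y}$ denote the expectation given $X_r=y$. We claim that, for $s\in\nu\N^*$,
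\begin{equation}\label{Hardy1}
(\psi^s*v^\eps*k^M_s)(r,y)\leq C\,\E_{r-s,y}\bigl[1-M_{[r-s,r+2s]}\bigr]\,.
\end{equation}
Since $\eps^2\leq s$, we have $\psi^s*v^\eps\leq C\psi^{2s}$. Consider a Brownian loop on $[r,r+s]$ whose root $z$ has density $\psi^{2s}(y-z)$. If it is killed, then it is killed during $[r,r+s/2]$ or during $[r+s/2,r+s]$. The law of the first piece is at most twice that of a Brownian motion with initial density $\psi^{2s}(y-\cdot)$. The second piece runs from some $z'$ to $z$, and
\[
\psi^{2s}(y-z)\,\psi^{s/2}(z-z')\leq\tfrac52\,\psi^s(0)\,\psi^{5s/2}(y-z')\,.
\]
So its law is at most $5/2$ times that of a Brownian motion with initial density $\psi^{5s/2}(y-\cdot)$. Shift both pieces forward in time by $s$, which does not change the obstacle. The two comparison laws are then those of $X$ on $[r+s,r+3s/2]$ and on $[r+3s/2,r+2s]$, given $X_{r-s}=y$. This proves \eqref{Hardy1}.

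By the Markov property at time $r-s$,
\[
\E\int_0^\infty\dd r\,M_{[0,r]}\,(v^\eps*k_s^M)(r,X_r)\leq s+C\int_s^\infty\dd r\,\E\bigl[M_{[0,r-s]}-M_{[0,r+2s]}\bigr]\leq Cs\,.
\]
Summing against $\nu\psi^s(0)$ gives $\E\int_0^\infty\dd r\,M_{[0,r]}(v^\eps*u^M_\sigma)(r,X_r)\leq C\sigma$, uniformly in the starting point and the starting time. We conclude as in Khasminskii's lemma \cite{Khas}: write the $n$-th power as $n!$ times an integral over $r_1<\dots<r_n$, bound $M(X)$ by $M_{[0,r_n]}$, and integrate out $r_n,\dots,r_1$ in turn.
\end{proof}

\begin{lemma}\label{lem:logR}
Suppose that $|\rho^M_\sigma-\varrho^\sigma+u^M_\sigma|\leq\delta$ for all obstacles $M$. Then
\[
-\delta|\bo|\leq\log R^M_\sigma(\bo)-\Bigl[(\varrho_\nu-\varrho^\sigma-\kappa)|\bo|-I_\nu(\bo)+D^M_\sigma(\bo)\Bigr]\leq\delta|\bo|+J_\sigma(\bo)\,.
\]
\end{lemma}

\begin{proof}
Let $M_\lambda=M\ee^{-\lambda\xi_\bo}$. By \eqref{density}, $\partial_\lambda\log Z_\sigma(M_\lambda)=-(v^\eps*\rho_\sigma^{M_\lambda})(\bo)$. Integrate over $\lambda\in[0,1]$, and use $1-M\leq1-M_\lambda\leq1-M+\xi_\bo$, which gives $D^M_\sigma\leq D^{M_\lambda}_\sigma\leq D^M_\sigma+J_\sigma$ at $\bo$.
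\end{proof}

\begin{lemma}\label{lem:lower}
If $\rho^M_\sigma\leq\varrho_\nu+C_0$ with $C_0\geq1$, then for $t\leq1$
\[
K^M_{\sigma,t}(x,y)\geq\int\W^t_{x,y}\,M-CC_0\,t^{1/2}\psi^{2t}(x-y)\,.
\]
\end{lemma}

\begin{proof}
Jensen's inequality and \eqref{density} give $R^M_\sigma\geq\ee^{-I_\nu-(C_0+\kappa)t}\geq1-|I_\nu|-(C_0+|\kappa|)t$. Now use Lemma \ref{lem:self} (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:UV}]
For $s\in\nu\N$, let $\mathrm H(s)$ be the statement that $|\rho^M_s-\varrho^s+u^M_s|\leq1$ for all $M$. It is trivial for $s=0$. We prove it for all $s\leq t_0$ by induction. No constant below depends on $t_0$, provided that $t_0$ is small.

Let $t\leq t_0$, assume $\mathrm H(t-\nu)$, and set $q=t^{-1/4}\geq4$. We claim that for all $M$ and all $\sigma\geq t-\nu$
\begin{equation}\label{qbound}
\int\W^t_{x,y}\,M\,(R^M_\sigma)^q\leq C/t\,.
\end{equation}
By \eqref{DLR} with $B=\R^2$ and Jensen's inequality, $M(R^M_\sigma)^q$ is bounded by an average of $M'(R^{M'}_{t-\nu})^q$ over obstacles $M'$. Hence we may take $\sigma=t-\nu$. If $t=\nu$ then $R^M_0=\ee^{\mu\nu}$, and \eqref{qbound} is clear. Otherwise, Lemma \ref{lem:logR} and $\varrho_\nu-\varrho^{t-\nu}\leq C\log t^{-1}$ give
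\[
\log R^M_\sigma(\omega)\leq Ct\log t^{-1}+\sum_{i=1,2}\bigl(-I_\nu+D^M_\sigma+2J_\sigma\bigr)(\omega^i)\,.
\]
By Cauchy--Schwarz, halving and H\"older's inequality, the left-hand side of \eqref{qbound} is at most
\[
\frac Ct\,\sup\Bigl(\E\,\ee^{-6qI_\nu(X)}\;\E\bigl[M(X)\,\ee^{6qD^M_\sigma(X)}\bigr]\;\E\,\ee^{12qJ_\sigma(X)}\Bigr)^{1/3},
\]
where the supremum is over obstacles, starting points, and durations at most $t$. The three factors are bounded by Lemmas \ref{lem:self} (i), \ref{lem:Hardy} and \ref{lem:J}, because $q^2t$, $q\sigma$ and $qt\sigma^{1/2}$ are small. This proves \eqref{qbound}.

Let $A=2\pi t\int\W^t_{x,y}M\leq\ee^{-|x-y|^2/2t}$. By H\"older's inequality and \eqref{qbound},
\begin{equation}\label{short}
2\pi tK^M_{\sigma,t}(x,y)\leq A\,(C/A)^{1/q}\leq A+\frac Cq\,A^{1/2}\,,\qquad t\int\W^t_{x,y}\,M(R^M_\sigma)^2\leq CA^{1/2}\,.
\end{equation}
Since $A^{1/2}\leq4\pi t\,\psi^{2t}(x-y)$, the first bound is (ii) for this $t$.

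Now let $\sigma\leq t_0$ and assume $\mathrm H(s)$ for all $s<\sigma$. Summing (ii) over $t\leq\sigma$ gives $\rho^M_\sigma\leq\varrho^\sigma-u^M_\sigma+C\sigma^{1/4}$, and in particular $\rho^M_\sigma\leq\varrho_\nu+2$. Lemma \ref{lem:lower} then gives $\rho^M_\sigma\geq\varrho^\sigma-u^M_\sigma-C\sigma^{1/2}$. This is (iii), and it implies $\mathrm H(\sigma)$ if $t_0$ is small. The induction is complete.

Finally, \eqref{chain} implies
\[
\bigl(M(R^M_\sigma)^2\bigr)(\bo\cup\bo')\leq\bigl(M(R^M_\sigma)^2\bigr)(\bo)\cdot\bigl(M^\bo(R^{M^\bo}_\sigma)^2\bigr)(\bo')\,.
\]
Cut a path of duration $t$ into at most $1+2t/t_0$ pieces of duration at most $t_0$, and integrate them out one at a time using \eqref{short}. This gives (i) for $j=2$. The case $j=1$ follows by Cauchy--Schwarz.
\end{proof}

\section{Reduction to static potentials}\label{sec:static}

We identify a path $\omega$ with the point $(|\omega|,\omega(|\omega|\,\cdot))$ of $(0,\infty)\times C([0,1];\R^2)$. Weak convergence of measures on paths is understood for durations in an arbitrary compact subinterval of $(0,\infty)$. For time-independent killing, results related to the following lemma go back to Baxter, Dal Maso and Mosco \cite{BDM}. We give a direct proof, which uses the recurrence of planar Brownian motion.

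\begin{lemma}\label{lem:static}
In the setting of Proposition \ref{prop:local} (ii), there are, after passing to a subsequence, potentials $U_m$ and measures $\bar\W\leq\W_0$ and $\bar\LL\leq\LL_0$ such that, weakly,
\[
\lim_n\ind_BM_n\W_{\nu_n}=\lim_m\ind_B\ee^{-U_m}\W_0=\bar\W\,,\qquad\lim_n\ind_BM_n\LL_{\nu_n}=\lim_m\ind_B\ee^{-U_m}\LL_0=\bar\LL\,.
\]
If $M_n=\ind_B\ee^{-U-\xi_n}$, then \eqref{Umclose} holds.
\end{lemma}

\begin{proof}
Only paths in $B$ matter, so we let $M_n$ act only inside $B$. That is, if $M_n$ is given by $\Lambda_n$ and $\xi_n$, we kill $X$ when it hits $B\setminus\Lambda_n$, and at rate $\ind_B\xi_n$. Let $\zeta$ be the killing time. We write $g_\lambda$ for the kernel of $(\lambda-\Delta/2)^{-1}$.

\emph{Step 1: the potentials.} Fix $m\in\N^*$ and let $k_n(r,x)=\E_{r,x}\,\ee^{-m(\zeta-r)}$. This function is $\nu_n$-periodic in $r$. It is bounded by the same expression with $\zeta$ replaced by the hitting time of $B$, which is a fixed integrable function of $x$. By the Markov property,
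\[
k_n(r,\cdot)\geq\ee^{-ms}\,\psi^s*k_n(r+s,\cdot)\qquad\text{for all real }s>0\,.
\]
By periodicity, the norms $\|k_n(r,\cdot)\|_1$ for different $r$ therefore agree up to a factor $\ee^{m\nu_n}$. Integrating the above inequality, we get $\|k_n(r,\cdot)-\psi^s*k_n(r+s,\cdot)\|_1\leq C_Bm(s+\nu_n)$. Averaging over $s\in[h,h+\nu_n]$ gives
\[
\|k_n(r,\cdot)-\psi^h*\bar k_n\|_1\leq C_B\bigl(m(h+\nu_n)+\nu_n/h\bigr)\,.
\]
Pass to a subsequence along which, for each $m$, $m\bar k_n$ has a weak-$*$ limit $U_m$. Letting $n\to\infty$ and then $h\to0$, we find
\begin{equation}\label{kconv}
\lim_n\sup_r\|mk_n(r,\cdot)-U_m\|_1=0\,,\qquad0\leq U_m\leq m\,.
\end{equation}
If $M_n=\ind_B\ee^{-U-\xi_n}$, let $k$ be defined like $k_n$ with $\xi_n=0$. Then $0\leq\bar k_n-k\leq g_m*(\ind_B\bar\xi_n)$. As $m\to\infty$ we have $mk\to U$ in $L^1(B)$ and $mg_m*\ee^{-c|\cdot|}\leq(1+o(1))\,\ee^{-c|\cdot|}$. This proves \eqref{Umclose}.

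\emph{Step 2: a modulus of continuity.} Fix $\lambda\geq1$, let $0\leq f\leq1$ be supported in a fixed compact set, and let $\varphi=(\lambda-\Delta/2+U_m)^{-1}f\in[0,1]$. With $d=m^{-1/2}\log^2m$, we claim that
\begin{equation}\label{modulus}
|\varphi(x)-\varphi(x')|\leq C_\lambda\,\frac{\log\log m}{\log m}\qquad\text{for }|x-x'|\leq d
\end{equation}
and $m$ large. We have $\varphi=g_\lambda*f-g_\lambda*F$, where $F=U_m\varphi$ satisfies $0\leq F\leq m$ and $g_\lambda*F\leq1$. The function $g_\lambda*f$ is Lipschitz, uniformly in $f$. We split $\int\dd y\,|g_\lambda(x-y)-g_\lambda(x'-y)|F(y)$ into three parts.
\begin{itemize}
\item For $|y-x|\geq d\log m$, the bound $|\nabla\log g_\lambda(z)|\leq C_\lambda(1+|z|^{-1})$ shows that the difference is at most $C_\lambda\,g_\lambda(x-y)/\log m$. This part contributes at most $C_\lambda/\log m$.
\item The points within distance $d_0=m^{-1/2}/\log m$ of $x$ or $x'$ contribute at most $C_\lambda md_0^2\log m=C_\lambda/\log m$.
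\item For the remaining $y$, the difference is at most $C_\lambda\log\log m$. Since $g_\lambda*F(x)\leq1$, the integral of $F$ over these $y$ is at most $C_\lambda/\log m$.
\end{itemize}
This proves \eqref{modulus}.

\emph{Step 3: resolvents.} Let $\mathcal G_nf(r,x)=\E_{r,x}\int_r^\zeta\dd t\,\ee^{-\lambda(t-r)}f(X_t)$. We claim that, uniformly in $r$ and $f$,
\begin{equation}\label{resolvent}
\mathcal G_nf(r,\cdot)-\varphi\to0\quad\text{in }L^1_{\mathrm{loc}}\,,\qquad\text{as $n\to\infty$ and then $m\to\infty$}\,.
\end{equation}
Take $r=0$ for notational simplicity. Set $Y_t=\ee^{-\lambda t}\varphi(X_t)$ for $t\geq0$, and $Y_t=\varphi(x)$ for $t<0$. By Dynkin's formula,
\[
\mathcal G_nf(0,x)-\varphi(x)=\E_{0,x}\Bigl[\int_0^\zeta\dd t\,U_m(X_t)Y_t-Y_\zeta\Bigr]\,.
\]
By \eqref{kconv}, we may replace $U_m(X_t)$ with $mk_n(t,X_t)$, at the cost of an error that vanishes in $L^1(\dd x)$ as $n\to\infty$. By the Markov property, we may then replace it with $m\ee^{-m(\zeta-t)}$. The result is
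\[
\E_{0,x}\Bigl[\ind_{\zeta<\infty}\int_0^\infty\dd s\,m\ee^{-ms}\,(Y_{\zeta-s}-Y_\zeta)\Bigr]-k_n(0,x)\,\varphi(x)\,.
\]
The last term has an integral converging to $m^{-1}\int U_m\varphi\leq m^{-1}\int f$. The first term is at most
\[
\frac2m+\E\sup\Bigl\{|Y_t-Y_{t'}|:|t-t'|\leq\frac{\log m}m\Bigr\}\,.
\]
Up to any fixed time, with probability tending to one, $X$ moves by less than $d$ on every interval of length $m^{-1}\log m$. Since $|Y_t|\leq\ee^{-\lambda t}$, the claim \eqref{resolvent} follows from \eqref{modulus}.

\emph{Step 4: path functionals.} Consider functionals of the form
\[
F(\omega)=f_0(\omega_0)\int_{0=t_0<t_1<\dots<t_j=|\omega|}\dd t_1\cdots\dd t_{j-1}\prod_{i=1}^j\ee^{-\lambda_i(t_i-t_{i-1})}f_i(\omega_{t_i})\,,
\]
with $\lambda_i\geq1$ and $f_i\in C_c(\R^2;[0,1])$. The integral $\int\W_0\,FM_n$ is an iterated resolvent. Replace the resolvents one at a time, starting from the last, and bound the remaining ones by free resolvents. Then \eqref{resolvent} gives
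\begin{equation}\label{weakstar}
\lim_m\limsup_n\Bigl|\int\W_0\,F\,(M_n-\ee^{-U_m})\Bigr|=0\,.
\end{equation}
A bounded function orthogonal to all such $F$ vanishes, by the uniqueness of Laplace transforms and the continuity of paths. So these $F$ span a dense subspace, and \eqref{weakstar} holds for all $F\in L^1(\W_0)$. Passing to a further subsequence, we find that $M_n$ and $\ee^{-U_m}$ have a common weak-$*$ limit in $L^\infty(\W_0)$.

\emph{Step 5: discrete durations and loops.} The measures in the statement are tight, being dominated by the free ones. So it suffices to test them against a bounded Lipschitz function $F$ supported on a compact range of durations. Write $M=\ind_BM_n$. Let $h\geq\nu=\nu_n$ be small, and let $\omega'$ be the restriction of $\omega$ to $[0,|\omega|-h-\vartheta]$, where $\vartheta$ is uniform on $[0,\nu]$.

Replacing $(FM)(\omega)$ with $(FM)(\omega')$ costs an error that vanishes as $h\to0$, uniformly in $n$. For the factor $F$ this follows from tightness. For the factor $M$ and open paths, it follows from $\nu\sum_t(M_{[0,t-2h]}-M_{[0,t]})\leq3h$. For loops, $M(\omega')-M(\omega)$ is at most the probability that all killing takes place in the last time block of length $h'$, where $h'\in\nu\N\cap[h+\nu,3h]$. The rotations of this event by multiples of $h'$ are disjoint and have equal measure, so the error is $O(h)$.

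The law of $\omega'$ has a density with respect to $\W_0$. For open paths the density is $1$. For loops it converges uniformly, as $\nu\to0$, to $\psi^h(\omega'_{|\omega'|}-\omega'_0)/(|\omega'|+h)$. The same approximation applies to $\ind_B\ee^{-U_m}$, with $\nu=\vartheta=0$. The lemma now follows from Step 4 by letting $h\to0$.
\end{proof}

For a fixed potential $U$, Step 5 also shows that $\ind_B\ee^{-U}\W_\nu\to\ind_B\ee^{-U}\W_0$ and $\ind_B\ee^{-U}\LL_\nu\to\ind_B\ee^{-U}\LL_0$ weakly.

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

In this section all obstacles contain the factor $\ind_B$. Constants may depend on $B$, $T$ and $f$, but not on the obstacle. We introduce a small cutoff $\sigma\leq t_0$ and take $\nu\leq\sigma^2$.

\subsection{Integrating out the short loops}
Let
\begin{equation}\label{defN}
N(f)=\sum_{n\geq0}\frac1{n!}\int\W_\nu^{\otimes p}(\dd\bo)\,\LL_\nu^{\otimes n}(\dd\eta)\,f(\partial\bo)\,w^M_\sigma(\bo\cup\eta)\,,
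\end{equation}
where the open paths have durations at most $T$ and the loops have durations in $(\sigma,T]$. Let $N$ be the same expression without open paths. Then $N=Z_T(M)/Z_\sigma(M)$ and $Q^T_\nu(M;f)=N(f)/N$.

Define $\tilde N(f)$ and $\tilde N$ by replacing $w^M_\sigma$ with
\begin{equation}\label{wtilde}
\tilde w(\bo)=M(\bo)\exp\bigl\{-I_\nu(\bo)+c_\sigma|\bo|+(v^\eps*\tilde u)(\bo)\bigr\}\,,
\end{equation}
where
\[
\tilde u=u^M_\sigma-u^M_{\sigma^2}\,,\qquad c_\sigma=\int_\sigma^\infty\dd t\,\ee^{-t}\psi^t(0)-\kappa-C_1\sigma^{1/4}\,,
\]
and $C_1$ is a large constant. The potential $\tilde u$ has to be kept, since its total effect on the loops of duration close to $\sigma$ need not be small.

\begin{lemma}\label{lem:cutoff}
For small $\sigma$, we have $|Q^T_\nu(M;f)-\tilde N(f)/\tilde N|\leq C\sigma^{1/5}$.
\end{lemma}

\begin{proof}
We have $\varrho_\nu-\varrho^\sigma=\int_\sigma^\infty\dd t\,\ee^{-t}\psi^t(0)+O(\sigma)$. By Proposition \ref{prop:UV} (iii) and Lemma \ref{lem:logR}, for $C_1$ large enough,
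\[
\ee^{-E}\,w^M_\sigma\leq\tilde w\leq w^M_\sigma\,,\qquad E(\bo)=2C_1\sigma^{1/4}|\bo|+D^M_{\sigma^2}(\bo)+J_\sigma(\bo)\,.
\]
Writing $\eta_>$ for the loops of $\eta$ longer than $\sigma$, we deduce from \eqref{chain} that
\[
\frac{|N(f)-\tilde N(f)|}N\leq C\int\W_\nu^{\otimes p}(\dd\bo)\,\ind_{\max_i|\omega_i|\leq T}\,w^M_T(\bo)\,\E_T^{M^\bo}\Bigl[\sum_iE(\omega_i)+E(\eta_>)\Bigr]\,.
\]
By \eqref{CS} and Lemmas \ref{lem:Hardy} and \ref{lem:J}, the terms $E(\omega_i)$ contribute $O(\sigma^{1/4})$. For a loop of duration $t\in(\sigma,T]$ and any obstacle $M'\leq M$, the same bounds and halving give
\[
\int\W^t_{x,x}\,w^{M'}_TE\leq\frac Ct\,\bigl(\sigma^{1/4}t+\sigma^2\bigr)\,.
\]
By \eqref{Mecke}, the expectation of $\sum_{\omega\in\eta_>}E(\omega)$ is therefore $O(\sigma^{1/4}\log\sigma^{-1})$.

The remaining part of $E(\eta_>)$ is $\sum_{\omega\in\eta_>}\int_{|\omega'|\leq\sigma}\LL_\nu(\dd\omega')\,\xi_\omega(\omega')\,\xi_{\eta_>\setminus\omega}(\omega')$. By Proposition \ref{prop:UV} (i), the mean of $\xi_{\eta_>}$ is pointwise at most $C\log\sigma^{-1}$, for every obstacle. Moreover $\int_{|\omega'|\leq\sigma}\LL_\nu(\dd\omega')\,\xi_\omega(\omega')\,|\omega'|\leq\sigma|\omega|$. By \eqref{Mecke}, this part has expectation $O(\sigma\log^2\sigma^{-1})$.

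Thus $|N(f)-\tilde N(f)|\leq C\sigma^{1/5}N$, and likewise $|N-\tilde N|\leq C\sigma^{1/5}N$. Since $|Q^T_\nu(M;f)|\leq C$, the claim follows.
\end{proof}

\subsection{The limit at fixed cutoff}
Let $L_\bo$ be the occupation measure of $\bo$. With $j^\delta=v^\delta*v^\delta$ and $\tau^\delta=\int j^\delta G$, define
\begin{equation}\label{Idelta}
I^\delta(\bo)=\tfrac12\langle L_\bo,j^\delta*L_\bo\rangle-\tau^\delta|\bo|\,.
\end{equation}
This is a continuous function of the paths. By Lemma \ref{lem:multi}, it approximates $I_\nu$ and converges as $\delta\to0$ to a limit $I_0$.

Given measures $\bar\W\leq\ind_B\W_0$ and $\bar\LL\leq\ind_B\LL_0$, let $\bar u$ be the mean occupation density of $\LL_0-\bar\LL$, restricted to durations in $(\sigma^2,\sigma]$. Define $\tilde N_0(f)$ and $\tilde N_0$ as in \eqref{defN}, with the measures $\bar\W,\bar\LL$ and the weight
\[
\exp\bigl\{-I_0(\bo)+c_\sigma|\bo|+\bar u(\bo)\bigr\}\,.
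\]
We set $\tilde Q^\sigma(\bar\W,\bar\LL)=\tilde N_0(f)/\tilde N_0$. If the measures are $\ind_B\ee^{-U}\W_0$ and $\ind_B\ee^{-U}\LL_0$, we write $\tilde Q^\sigma(U)$.

\begin{lemma}\label{lem:fixed}
If $\nu_n\to0$, $M_n\W_{\nu_n}\to\bar\W$ and $M_n\LL_{\nu_n}\to\bar\LL$, then $\tilde N(f)/\tilde N\to\tilde Q^\sigma(\bar\W,\bar\LL)$. If $\ind_B\ee^{-U_m}\W_0\to\bar\W$ and $\ind_B\ee^{-U_m}\LL_0\to\bar\LL$, then $\tilde Q^\sigma(U_m)\to\tilde Q^\sigma(\bar\W,\bar\LL)$.
\end{lemma}

\begin{proof}
We have $0\leq\tilde u\leq C_\sigma$. By the superadditivity of $I_\nu$, halving and Lemma \ref{lem:self} (i), the exponential in \eqref{wtilde}, for $p$ paths and $k$ loops in $B$, has norm at most $C_\sigma^{k+1}$ in $L^2$ of the free measure. Up to errors that are uniformly small, we may therefore truncate the series in \eqref{defN}, truncate the exponential at a large value, and discard very short open paths. It remains to approximate the exponent in $L^1$ of the free measure by continuous functionals, uniformly for small $\nu$.

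For $I_\nu$ this is Lemma \ref{lem:multi}. The time average of $\tilde u$ is the occupation density of $(1-M_n)\LL_{\nu_n}$ restricted to durations in $(\sigma^2,\sigma]$, and the period tends to zero. Hence $H_n=v^\eps*\tilde u-\bar u$ tends to zero weakly-$*$ in $L^\infty(\R\times\R^2)$. For paths starting in $B$, the second moment of $H_n(\omega)$ is the integral of $H_n\otimes H_n$ against a product of heat kernels that converges in $L^1$. So it tends to zero. In the same way, $\bar u(\omega)$ is approximated by replacing $\bar u$ with a mollification.

The first claim now follows from the weak convergence of product measures and from $\tilde N\geq1$. The $L^2$ bound passes to $I_0$ by Fatou's lemma, so the same argument proves the second claim.
\end{proof}

\subsection{Identification of the field theory}
Fix a potential $U$ and abbreviate $G^U=G^{B,U}$. Let $\wick{\cdot}_U$ denote Wick ordering with respect to $G^U$, and let $\Phi=\wick{|\phi|^2}_U$. With $k_t(x)$ the probability that a loop of duration $t$ rooted at $x$ is killed by $\ind_B\ee^{-U}$, we have
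\[
u(x):=(G-G^U)(x,x)=\int_0^\infty\dd t\,\ee^{-t}\psi^t(0)\,k_t(x)\,.
\]
Up to an additive constant, $V=\frac12\int_B\wick{|\phi|^4}_U+\langle\kappa-1-2u,\Phi\rangle$.

\begin{lemma}\label{lem:Vdelta}
Let $V^\delta=\frac12\langle\Phi,j^\delta*\Phi\rangle+\langle\kappa-1-u-\tau^\delta,\Phi\rangle$. Then $V^\delta-\E V^\delta\to V-\E V$ in $L^2$.
\end{lemma}

\begin{proof}
This is an approximation of the type used in \cite{FKSS25,CKRT}. By Wick's theorem, $\frac12\langle\Phi,j^\delta*\Phi\rangle-\tau^\delta\langle1,\Phi\rangle$ is the sum of a constant and of the three terms
\begin{gather*}
\frac12\iint j^\delta(x-y)\,\wick{|\phi(x)|^2|\phi(y)|^2}_U\,,\qquad-\iint j^\delta(x-y)\,(G-G^U)(x,y)\,\wick{\bar\phi(x)\phi(y)}_U\,,\\
\int\dd z\,j^\delta(z)\,G(z)\,\wick{\langle\phi,(\mathsf T_z-1)\phi\rangle}_U\,,
\end{gather*}
where $\mathsf T_z$ is translation by $z$. The first converges to $\frac12\int\wick{|\phi|^4}_U$, by the continuity of translations in $L^4$ applied to the kernel $G^U$. The kernel $G-G^U$ is continuous on $B\times B$ and bounded by $C_U(1+\log_+\operatorname{dist}(x,\partial B)^{-1})$. Hence the second term converges to $-\langle u,\Phi\rangle$.

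Finally, the $L^2$ norm of $\wick{\langle\phi,(\mathsf T_z-1)\phi\rangle}_U$ is the Hilbert--Schmidt norm of $(G^U)^{1/2}(\mathsf T_z-1)(G^U)^{1/2}$. This operator has norm $O(|z|)$, because $G^U\leq G$ as operators. It is bounded in the Schatten class $\mathfrak S^{3/2}$, by Weyl's law. Its Hilbert--Schmidt norm is therefore $O(|z|^{1/4})$, and the third term tends to zero.
\end{proof}

Let $\PP$ be the law of a Poisson process of loops with intensity $\ind_B\ee^{-U(\omega)-|\omega|}\LL_0$, and let $\tilde L$ be its centred occupation field. Let $\QQ$ be the product of $\PP$ with the finite measure $(\ind_B\ee^{-U(\omega)-|\omega|}\W_0)^{\otimes p}$. The isomorphism theorem of Symanzik and Dynkin \cite{Symanzik,Dynkin,LeJan} states that, for measurable $F\geq0$ and $f\geq0$,
\begin{equation}\label{iso}
\E\Bigl[F(\Phi)\int\dd\bx\,\dd\by\,f(\bx,\by)\prod_i\phi(x_i)\bar\phi(y_i)\Bigr]=\QQ\bigl[f(\partial\bo)\,F(\tilde L+L_\bo)\bigr]\,.
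\end{equation}
(For $F(\Phi)=\ee^{-\langle h,\Phi\rangle}$ with $h\geq0$, both sides equal $\det_2(1+G^Uh)^{-1}$ times the permanent of $G^{U+h}$ tested against $f$.)

By Lemma \ref{lem:Vdelta}, $V$ is a measurable function of $\Phi$, and we evaluate it at $\tilde L+L_\bo$. By \eqref{iso} with $f=1$ and H\"older's inequality, the convergence in Lemma \ref{lem:Vdelta} holds in $L^1(\QQ)$, and $\ee^{-V}\in L^2(\QQ)$. Let $A_T$ be the event that no path or loop is longer than $T$, and define
\[
Q^T_0(U;f)=\frac{\QQ[f(\partial\bo)\,\ee^{-V}\ind_{A_T}]}{\PP[\ee^{-V}\ind_{A_T}]}\,.
\]
By \eqref{iso} and dominated convergence, $Q^T_0(U;f)\to\gamma^{B,U}_p[f]$ as $T\to\infty$.

\begin{lemma}\label{lem:ident}
For fixed $U$, we have $\tilde Q^\sigma(U)\to Q^T_0(U;f)$ as $\sigma\to0$.
\end{lemma}

\begin{proof}
Let $\eta$ be the set of loops longer than $\sigma$, and let $V_\sigma$ be the conditional expectation of $V$ given $\bo$ and $\eta$. We have $\tilde L+L_\bo=L_{\bo\cup\eta}-\rho^>+\tilde L^\leq$, where $\tilde L^\leq$ is centred and independent of $(\bo,\eta)$, and $\rho^>=\int_\sigma^\infty\dd t\,\ee^{-t}\psi^t(0)(1-k_t)$. So the conditional expectation of $V^\delta$ is
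\[
I^\delta(\bo\cup\eta)+\bigl\langle\kappa-1-u-j^\delta*\rho^>,L_{\bo\cup\eta}\bigr\rangle
\]
plus a constant that does not depend on $p$. Letting $\delta\to0$, we obtain on $A_T$, with $u^\sigma=\int_0^\sigma\dd t\,\ee^{-t}\psi^t(0)k_t$,
\[
V_\sigma=I_0(\bo\cup\eta)+\Bigl(\kappa-1-\int_\sigma^\infty\dd t\,\ee^{-t}\psi^t(0)\Bigr)|\bo\cup\eta|-u^\sigma(\bo\cup\eta)+\text{const}\,.
\]
We compare this with the definition of $\tilde Q^\sigma(U)$, in which $\bar u=\int_{\sigma^2}^\sigma\dd t\,\psi^t(0)k_t$, recalling the factor $\ee^{-|\omega|}$ in $\QQ$. The result is
\[
\tilde Q^\sigma(U)=\frac{\QQ[f(\partial\bo)\,\ee^{-V_\sigma-E_\sigma}\ind_{A_T}]}{\PP[\ee^{-V_\sigma-E_\sigma}\ind_{A_T}]}\,,\qquad0\leq E_\sigma\leq C_1\sigma^{1/4}|\bo\cup\eta|+u^{\sigma^2}(\bo\cup\eta)\,.
\]
The mean occupation density of $\bo\cup\eta$ is $O(\log\sigma^{-1})$. Since $\int_Bk_t\leq C_U\sqrt t$, we also have $\int_Bu^{\sigma^2}\leq C_U\sigma$. Hence $E_\sigma\to0$ in $L^1$. By martingale convergence $V_\sigma\to V$, and by Jensen's inequality $\ee^{-V_\sigma}$ is bounded in $L^2$. The claim follows.
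\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By Lemmas \ref{lem:cutoff} and \ref{lem:fixed}, every limit point of $Q^T_\nu(\ind_B\ee^{-U};f)$ lies within $C\sigma^{1/5}$ of $\tilde Q^\sigma(U)$. With Lemma \ref{lem:ident}, this proves (i). It also shows that
\[
|Q^T_0(U;f)-\tilde Q^\sigma(U)|\leq C\sigma^{1/5}\,,
\]
with $C$ \emph{independent of $U$}. For (ii), take the subsequence and the $U_m$ from Lemma \ref{lem:static}. By Lemmas \ref{lem:cutoff} and \ref{lem:fixed} and the last display, all limit points of $Q^T_{\nu_n}(\ind_BM_n;f)$ and of $Q^T_0(U_m;f)$ lie within $C\sigma^{1/5}$ of $\tilde Q^\sigma(\bar\W,\bar\LL)$. Let $\sigma\to0$.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

We first note two consequences of Proposition \ref{prop:UV}. For $\sigma\geq1$, \eqref{chain} gives
\begin{equation}\label{split}
K^M_{\sigma,s+t}(x,y)=\int\dd z\int\W^t_{z,y}(\dd\omega)\,w^M_\sigma(\omega)\,K^{M^\omega}_{\sigma,s}(x,z)\leq C\ee^{Cs}\int\dd z\,\psi^{2s}(x-z)\,K^M_{\sigma,t}(z,y)\,,
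\end{equation}
and the same holds with the two ends exchanged. Next, let $2\leq T\leq\sigma\leq\infty$. Since $\PP^M_\sigma(A_T)=Z_T(M)/Z_\sigma(M)$, we have
\begin{equation}\label{long}
w^M_T(\bo)=w^M_\sigma(\bo)\,\frac{\PP^{M^\bo}_\sigma(A_T)}{\PP^M_\sigma(A_T)}\,,\qquad\PP^M_\sigma(A_T^c)\leq\nu\sum_{T<t\leq\sigma}\frac1t\int\dd x\,K^M_{\sigma,t}(x,x)\leq\frac CT\,Q^\sigma_\nu(M;1)\,.
\end{equation}
Here $1$ is the constant function with $p=1$, and we used \eqref{Mecke} and \eqref{split} with $s=\nu\lceil1/\nu\rceil$. In particular, for $f\geq0$,
\begin{equation}\label{compare}
Q^T_\nu(M;f)\Bigl(1-\frac CT\,Q^\sigma_\nu(M;1)\Bigr)\leq Q^\sigma_\nu(M;f)\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm:decay}}
We begin with (i), so let $\chi_a=\chi_a(\kappa)<\infty$. Constants may now depend on $a$.

\emph{Step 1: monotonicity in the limit.} Let $p=1$, let $f\geq0$ be continuous, and fix a square $B$. In \eqref{compare} take $M=\ind_B\ee^{-U}$, and let $\nu\to0$ and then $\sigma\to\infty$. Propositions \ref{prop:local} (i) and \ref{prop:known} (ii) give
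\[
Q^T_0(U;f)\,\bigl(1-C|B|\chi_0/T\bigr)\leq\gamma_1^{B,U}[f]\leq\gamma^0_1[f]
\]
for every potential $U$. By Proposition \ref{prop:local} (ii), for $T\geq T_B:=2+2C|B|\chi_0$,
\begin{equation}\label{key}
\limsup_{\nu\to0}\,\sup_M\,Q^T_\nu(\ind_BM;f)\leq2\,\gamma^0_1[f]\,.
\end{equation}

\emph{Step 2: paths of bounded duration.} Define
\[
Y_\sigma(t_*;a,b)=\sup_{M,x}\,\nu\sum_{t\leq t_*}\int\dd y\,K^M_{\sigma,t}(x,y)\,\ee^{a|x-y|+bt}\,,
\]
which is finite for $t_*<\infty$ by Proposition \ref{prop:UV} (i). We claim that there is a constant $C_2$ with the following property: for every $T_0\geq2$ there is $T_*$ such that
\begin{equation}\label{finite}
\limsup_{\nu\to0}\,\sup_{\sigma\geq T_*}Y_\sigma(T_0;a,0)\leq C_2\,.
\end{equation}
By translation we may take $x=0$. By \eqref{split} with $s=\nu\lceil1/\nu\rceil$, the sum is at most
\[
C+C\,\nu\sum_{t\leq T_0}\int\dd z\,\dd y\,f(z,y)\,K^M_{\sigma,t}(z,y)\,,\qquad f(z,y)=\ee^{-|z|+a|z-y|}\,,
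\]
with $C$ independent of $T_0$. By \eqref{CS}, we can choose a centred square $B$, depending on $T_0$, such that the paths not contained in $B$ contribute at most $1$. Let $T_*=\max(T_0,T_B)$. By \eqref{DLR} with $\sigma'=T_*$, the paths in $B$ contribute at most $C\sup_{M'}Q^{T_*}_\nu(\ind_BM';f)$. Since $\gamma_1^0[f]=2\pi\chi_a$, the claim follows from \eqref{key}.

\emph{Step 3: the finite-size criterion.} We may assume $C_2\geq1$. Fix $T_0=8C_2$. By \eqref{finite} and Proposition \ref{prop:UV} (i), there is $b>0$ such that, with $a'=a+b$ and $Y(t_*)=Y_\sigma(t_*;a',b)$,
\[
Y(T_0)\leq3C_2\qquad\text{for all small $\nu$ and all }\sigma\geq T_*\,.
\]
Cut each path of duration $t>T_0$ at a time $s\leq T_0$, and use \eqref{chain} to treat the first piece as an obstacle for the second. Averaging over the $\lfloor T_0/\nu\rfloor$ choices of $s$ and summing over $t\leq t_*$, we get
\[
Y(t_*)\leq Y(T_0)+\frac{Y(T_0)}{T_0-\nu}\,Y(t_*)\leq3C_2+\frac12Y(t_*)\,.
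\]
Hence $Y(\infty)\leq6C_2$. Now use \eqref{split} with the ends exchanged, averaged over $s\in[1/2,1]$. This gives
\begin{equation}\label{tail}
K^M_{\sigma,t}(x,y)\leq C\ee^{-bt-a'|x-y|}\qquad\text{for }t\geq2\,,\ \sigma\geq T_*
\end{equation}
and all obstacles $M$. For $t\leq2$ we use Proposition \ref{prop:UV} (i). Summing over $t$ proves (i) for $p=1$ and for every obstacle. The case of general $p$ follows from \eqref{chain}.

\emph{Proof of (ii).} Suppose that the supremum in (ii) is bounded by $A$ along a sequence $\nu\to0$. Let $f(x,y)=f_0(x)\ee^{a|x-y|}$, where $f_0\in C_c(\R^2)$ is a probability density. Then $Q^\infty_\nu(\ind_B;1)\leq A|B|$ and $Q^\infty_\nu(\ind_B;f)\leq A$. Use \eqref{compare} with $\sigma=\infty$, and let $\nu\to0$ and then $T\to\infty$. This gives $\gamma_1^{B,0}[f]\leq A$ for all $B$, so that $\chi_a\leq A$. \qed

\subsection{Proof of Theorem \ref{thm:conv}}
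We use \eqref{tail} with $a=0$. Let $f\in C_c(\R^{4p})$.

\emph{Step 1: a fixed square.} By \eqref{tail}, $Q^\sigma_\nu(\ind_BM;1)\leq C|B|$ for all $M$ and all $\sigma\geq T_*$. Hence \eqref{long} and \eqref{tail} give
\[
|Q^T_\nu(\ind_BM;f)-Q^\sigma_\nu(\ind_BM;f)|\leq C_{B,f}/T
\]
for large $T$ and all $\sigma\in[T,\infty]$. By Proposition \ref{prop:local} (i), it follows that $|Q^T_0(U;f)-\gamma^{B,U}_p[f]|\leq C_{B,f}/T$, uniformly in $U$. Therefore Proposition \ref{prop:local} remains true for $T=\infty$, with $Q_0^\infty(U;f)=\gamma_p^{B,U}[f]$.

In particular, $\gamma_p^{B,U}$ and $\gamma_p^U$ satisfy the bound of Theorem \ref{thm:decay} (i). We insert this bound into Proposition \ref{prop:known} (iii), and compare two potentials with their minimum. This gives
\[
\bigl|\gamma_p^{B,U}[f]-\gamma_p^{B,U'}[f]\bigr|\leq C_f\int_B\dd z\,\ee^{-c|z|}|U-U'|\,,
\]
with $C_f$ and $c$ independent of $B$. With \eqref{Umclose}, we conclude that for all $B$ and $\delta>0$
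\begin{equation}\label{stable}
\limsup_{\nu\to0}\,\sup\Bigl\{\bigl|Q^\infty_\nu(\ind_B\ee^{-U-\xi};f)-\gamma_p^{B,U}[f]\bigr|:\int_B\dd z\,\ee^{-c|z|}\,\bar\xi\leq\delta\Bigr\}\leq C_f\,\delta\,.
\end{equation}

\emph{Step 2: weak convergence.} Let $M=\ind_\Lambda\ee^{-U}$ with $\Lambda\supset B$, and let $\eta'$ be the set of loops not contained in $B$. Below, $o_B(1)$ denotes a quantity that tends to zero as $B\to\R^2$, uniformly in $\nu$ and $\Lambda$. By \eqref{tail} and \eqref{CS}, the open paths that leave $B$ contribute $o_B(1)$ to \eqref{FK}. So \eqref{DLR} gives
\[
\nu^p\,\Gamma_p^{\Lambda,U}[f]=\E^M_\infty\bigl[Q^\infty_\nu(\ind_B\ee^{-U-\xi_{\eta'}};f)\bigr]+o_B(1)\,.
\]
Let $z\in B$ be at distance $d$ from $\partial B$. By \eqref{CS}, the loops rooted at $z$ that leave $B$ contribute at most $Ct^{-1}\ee^{Ct-cd^2/t}$ to $K^M_{\infty,t}(z,z)$. Combining this with \eqref{tail}, we see that the mean density of $\eta'$ at $z$ is at most $C(1+\log_+d^{-1})\ee^{-cd}$. Outside $B$, only a layer of width $\eps$ contributes to $\xi_{\eta'}$ on $B$, and there the density is at most $C\log\nu^{-1}$. Hence
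\[
\limsup_{\nu\to0}\,\sup_{\Lambda\supset B}\,\E^M_\infty\int_B\dd z\,\ee^{-c|z|}\,\bar\xi_{\eta'}\longrightarrow0\qquad\text{as }B\to\R^2\,.
\]
We also have $|Q^\infty_\nu(M';f)|\leq C_f$ for every obstacle $M'$. Markov's inequality, \eqref{stable}, and $\gamma_p^{B,U}\uparrow\gamma_p^U$ now yield $\nu^p\Gamma_p^{\Lambda,U}[f]\to\gamma^U_p[f]$.

\emph{Step 3: convergence in $L^r_{\mathrm{loc}}$.} Abbreviate $\Gamma_p=\Gamma_p^{\Lambda,U}$, and let $s\leq t_0$. (We round $s$ to a multiple of $\nu$, which does not affect the limits.) Cut off a piece of duration $s$ at each of the $2p$ ends in turn, and apply \eqref{chain} and Proposition \ref{prop:UV} (ii). Paths of duration at most $s$ contribute $O(s)$ in $L^1$ on any unit cube. We obtain
\[
\nu^p\Gamma_p\leq(\psi^s)^{\otimes2p}*\nu^p\Gamma_p+e_s\,,
\]
where $e_s$ has $L^1$ norm $O(s^{1/4})$ on any unit cube. By Step 2 and Theorem \ref{thm:decay}, the convolution converges locally uniformly to $(\psi^s)^{\otimes2p}*\gamma^U_p$. Letting $s\to0$, we find that $(\nu^p\Gamma_p-\gamma^U_p)_+\to0$ in $L^1_{\mathrm{loc}}$. Together with weak convergence, this gives convergence in $L^1_{\mathrm{loc}}$. By Theorem \ref{thm:decay}, it holds in every $L^r_{\mathrm{loc}}$ with $r<\infty$.

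\emph{Step 4: uniform convergence for $p=1$.} By Proposition \ref{prop:UV} and \eqref{tail}, we have $\rho^{M'}_\infty\leq\varrho_\nu+C$ for all obstacles $M'$, so that Lemma \ref{lem:lower} applies. Let $x$ be in a fixed compact set and let $\Lambda$ be large. For $t\leq t_0$ we have $\int\W^t_{x,z}(1-M)\leq C_Ut\,\psi^{2t}(x-z)$. Hence, for any family $\bo$, including the empty one,
\[
\bigl|K^{M^\bo}_{\infty,t}(x,z)-\psi^t(x-z)\bigr|\leq C_U\,t^{1/4}\psi^{2t}(x-z)+\int\W^t_{x,z}(\dd\omega')\,\bigl(1\wedge\xi_\bo(\omega')\bigr)\,.
\]
We use this with $\bo=\emptyset$ for the terms $t\leq s$ of \eqref{FK}, and in the identity \eqref{split} for the other terms. The first term on the right contributes $O(s^{1/4}\log s^{-1})$ in total.

In the second term, the paths $\omega$ longer than $T$ contribute $O(\ee^{-bT})$. For a bridge of duration $t'=s+t$, with $t\leq T$, the mean interaction between its first piece $\omega'$ and the rest $\omega$ is at most
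\[
\nu\sum_{s'<t'}\min(s,s',t'-s')\,\frac{t'}{2\pi s'(t'-s')}\leq C_T\,s\log s^{-1}\,.
\]
By \eqref{CS} and Cauchy--Schwarz, these paths contribute at most $C_Ts^{1/2}\log^{3/2}s^{-1}$. Thus, uniformly in $\nu$, $\Lambda$ and $y$,
\[
\nu\Gamma_1(x,y)=\nu\sum_{t\leq s}\psi^t(x-y)+\int\dd z\,\psi^s(x-z)\,\nu\Gamma_1(z,y)+o_s(1)\,,
\]
where $o_s(1)\to0$ as $s\to0$. The same holds in the variable $y$, and also for $G_\nu$ in place of $\nu\Gamma_1$. Consequently, on compact sets,
\[
\nu\Gamma_1-G_\nu=(\psi^s)^{\otimes2}*(\nu\Gamma_1-G_\nu)+o_s(1)\,.
\]
For fixed $s$, the convolution converges locally uniformly to a continuous function. So $\nu\Gamma_1-G_\nu$ converges locally uniformly to a continuous limit, which equals $\gamma_1^U-G$ by Step 2. \qed

\subsection{Proof of Corollary \ref{cor:Tc}}
Measure lengths in units of $\sqrt{\beta/g}$. The gas then becomes that of Section 2, with $\nu=g$ and $\eps=r\sqrt{g/\beta}$, and Assumption \ref{ass} holds for small $g$. The one-particle density matrix in the original units is $\beta^{-1}\nu\Gamma_1$.

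Choose $\kappa$ in the massive phase with $2\pi n(\kappa)>\log\Xi'$. By Theorem \ref{thm:conv} and translation invariance, at the chemical potential $\mu$ of \eqref{mu} we have
\[
2\pi\nu\Gamma_1(x,x)\geq\log g^{-1}+\log\Xi'+c
\]
for all small $g$ and all $x$ far enough from the boundary. So for large $L$ the mean density at $\mu$ exceeds that of the given states. The mean density increases with the chemical potential. Hence the chemical potentials $\mu_L$ of the given states satisfy $\mu_L\leq\mu$ for large $L$. Now apply Theorem \ref{thm:decay} (i) with the constant potential $U=\mu-\mu_L$. \qed

\appendix
\section{Self-interaction of Brownian motion}\label{app}

The estimates of this appendix are versions, with periodic time, of Varadhan's renormalisation and of its treatment by dyadic decomposition \cite{Varadhan,LeGall}. Fix $T\geq1$, and let $X$ have duration $t\leq T$. Assumption \ref{ass} gives $\nu\log\eps^{-1}\leq\nu^{1/2}$.

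\begin{lemma}\label{lem:self}
\leavevmode
\begin{enumerate}
\item $\E I_\nu(X)^2\leq C_Tt$, and $\E\,\ee^{-qI_\nu(X)}\leq\exp(C_T(q^2t+qt^{1/2}))$ for all $q\geq0$.
\item For $t\leq1$, we have $\int\W^t_{x,y}\,|I_\nu|\leq Ct^{1/2}\psi^{2t}(x-y)$.
\item Uniformly in $t\leq T$, we have $I_\nu(X)-I^\delta(X)\to0$ in $L^2$ as $\nu,\delta\to0$, and $I^\delta(X)$ is Cauchy in $L^2$ as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{lags}
I_\nu(X)=\nu\sum_s\Bigl[\int_0^{(t-s)_+}\dd r\,v^\eps(X_{r+s}-X_r)-t\ee^{-s}\int v^\eps\psi^s\Bigr]\,.
\end{equation}
The same formula holds for $I^\delta$, with $\int\dd s$ and $j^\delta$. Since $\int v^\eps\psi^s\leq1/(2\pi s)$, the mean of \eqref{lags} is $O_T(t+t\log_+t^{-1})$, and the lags $s\leq h$ contribute $O_T(h)$ to it.

Let $\Delta_1,\Delta_2$ be the increments of $X$ over intervals of lengths $s_1,s_2\geq s$, whose intersection has length $o$ and whose symmetric difference has length $d$. Then $s_1s_2-o^2\geq sd/2$. The joint density of the increments is at most $(2\pi)^{-2}(s_1s_2-o^2)^{-1}$, and $v^\eps\leq C\eps^{-2}$. Therefore
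\begin{equation}\label{twoinc}
\E\bigl[v^\eps(\Delta_1)\,v^\eps(\Delta_2)\bigr]\leq\frac C{s\,(d+\eps^2)}\,.
\end{equation}

(i) For $s=2^k\nu$, let $Y\geq0$ be the part of $\V(X)$ with lag in $[s,2s)$ and with $r$ in a given block of length $s$. By \eqref{twoinc},
\[
\E Y^2\leq C\nu^2\sum_{s_1,s_2\in[s,2s)}\log\frac{4s}{|s_1-s_2|+\eps^2}\leq C_T\bigl(s^2+s\nu^{1/2}\bigr)\leq C_T\,s^{3/2}\,.
\]
Since $Y\geq0$, we have $\E\,\ee^{-q(Y-\E Y)}\leq\ee^{q^2\E Y^2/2}$. At scale $s$ there are at most $2t/s$ blocks, and they form three families of independent variables. The centred sum $Z$ of each family therefore satisfies
\[
\E Z^2\leq b^2\,,\qquad\E\,\ee^{-qZ}\leq\ee^{q^2b^2/2}\,,\qquad b=C_T\,t^{1/2}s^{1/4}\,.
\]
By the inequalities of Minkowski and H\"older, these two bounds hold for a sum of such variables, with $b$ replaced by the sum of the $b$'s. Summing over scales proves (i). The argument also shows that the lags $s\leq h$ contribute $O_T(h^{1/4})$ to \eqref{lags} in $L^2$. The same holds for $I^\delta$.

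(ii) The case $t=\nu$ is trivial. Otherwise, superadditivity, halving, Cauchy--Schwarz and (i) give $\int\W^t_{x,y}(I_\nu)_-\leq C\psi^t(x-y)^{1/2}\leq Ct^{1/2}\psi^{2t}(x-y)$. An increment of the bridge over a lag $s$ has density at most $t/(2\pi s(t-s))$. So the mean of $\V$ under the bridge is at most $t\varrho^t\leq t(\tau_\nu+C)$. Now use $|I_\nu|=I_\nu+2(I_\nu)_-$.

(iii) It suffices to consider the lags $s>h$, for fixed $h>0$. The subtracted constants have a common limit. Let $A$ and $A'$ be the random parts of the two functionals to be compared. Each of $\E A^2$, $\E AA'$ and $\E A'^2$ is an integral, or a Riemann sum, over pairs of intervals. On the set $d\geq d_0$, the integrand converges uniformly to $(2\pi)^{-2}(s_1s_2-o^2)^{-1}$. By the bounds leading to \eqref{twoinc}, the set $d<d_0$ contributes $O_{h,T}(d_0+\nu^{1/2})$. The three quantities thus have the same limit, and $\E(A-A')^2\to0$.
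\end{proof}

\begin{lemma}\label{lem:multi}
For $\nu\geq0$, let $\mathbb X_\nu$ be the restriction of $\W_\nu^{\otimes p}\otimes\LL_\nu^{\otimes k}$ to paths in a square $B$, with durations at most $T$, and at least $\sigma>0$ for the loops. Then $\|I_\nu-I^\delta\|_{L^1(\mathbb X_\nu)}\to0$ as $\nu,\delta\to0$. Moreover, $I^\delta$ converges in $L^1(\mathbb X_0)$ to a limit $I_0$.
\end{lemma}

\begin{proof}
Cut each loop, at multiples of $\nu$, into three arcs of comparable durations, and regard each open path as a single arc. Both $I_\nu$ and $I^\delta$ are sums of terms involving one or two arcs. Two arcs of the same loop form a path whose increments have a bounded density with respect to those of $X$. For such terms we apply Lemma \ref{lem:self} (iii).

If two arcs $\omega,\omega'$ belong to different paths, join them by an independent Brownian bridge $\omega''$ of duration close to $1$. As the endpoints lie in $B$, the concatenation again has a bounded density with respect to $X$. For either functional $I$, the mutual term of $\omega$ and $\omega'$ equals $I(\omega\omega''\omega')-I(\omega\omega'')-I(\omega''\omega')+I(\omega'')$. So Lemma \ref{lem:self} (iii) applies once more.
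\end{proof}

\begin{lemma}\label{lem:J}
For $\sigma\leq1$ and $n\geq1$, we have $\E J_\sigma(X)^n\leq n!\,(C_T\,t\,\sigma^{1/2})^n$.
\end{lemma}

\begin{proof}
Write $\xi_X(\omega')^2$ as an integral over two times on the loop $\omega'$, and use $\psi^b\psi^{s-b}=\psi^s(0)\,\psi^{b(s-b)/s}$. This gives
\[
J_\sigma(X)=2\int_0^t\dd r\int_r^t\dd r'\,\Theta_{r'-r}(X_{r'}-X_r)\,,\qquad\Theta_\alpha=\nu^2\sum_{s\leq\sigma}\psi^s(0)\sum_{b\in(0,s)\cap(\alpha+\nu\mathbb Z)}v^\eps*v^\eps*\psi^{b(s-b)/s}\,.
\]
Each interval $[i\nu,(i+1)\nu)$ contains $\min(b,s-b)$ for at most two values of $b$. Hence
\[
\int_0^T\dd r\,\sup_\alpha\|\psi^r*\Theta_\alpha\|_\infty\leq C\nu^2\sum_{s\leq\sigma}\frac1s\sum_{i=0}^{s/\nu}\int_0^T\frac{\dd r}{r+\eps^2+i\nu}\leq C_T\Bigl(\nu^{1/2}\log\frac{2\sigma}\nu+\sigma\log\frac2\sigma\Bigr)\leq C_T\,\sigma^{1/2}\,.
\]
By the Markov property, as in Lemma \ref{lem:Hardy}, the $n$-th moment of the integral over $r'$ is at most $n!\,(C_T\sigma^{1/2})^n$. Minkowski's inequality in $r$ completes the proof.
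\end{proof}

\end{document}
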